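\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad \textrm{and} \quad}
\newcommand{\FD}{\widehat{\Gamma}_{\mathrm{FD}}}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bohr sets of polylogarithmic rank]{Bohr sets of polylogarithmic rank in triple products of large sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
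Bj\"orklund and Griesmer showed that if $A$ and $B$ have densities $\alpha$ and $\beta$ in an amenable group, then $ABB^{-1}$ contains a translate of a Bohr set of rank $O(\alpha^{-2}\beta^{-2})$ and radius $\beta/2$. Under the same hypotheses we obtain rank $O(\log(2/\alpha)\log^{2+o(1)}(2/\beta))$ and radius $1$. The same argument finds a Bohr set of rank $O(\log^{2+o(1)}(2/\beta))$ in $BB^{-1}BB^{-1}$. Both bounds are new even in $\bF_2^n$, where the best exponent known for four summands was $3$.
\end{abstract}

\maketitle

\section{Main results}

Throughout, $\Gamma$ is a discrete group, and $\FD$ is the set of equivalence classes of its finite-dimensional irreducible unitary representations. For $\sigma \in \FD$, put $|\gamma|_\sigma = \|\sigma(\gamma) - \id\|_{\mathrm{op}}$. A finite set $S \subset \FD$ and a number $\delta > 0$ determine the \textbf{Bohr set}
\[
U_{S,\delta} = \big\{ \gamma \in \Gamma \, : \, |\gamma|_\sigma < \delta \enskip \textrm{for all $\sigma \in S$} \big\}
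\]
of \textbf{rank} $|S|$ and \textbf{radius} $\delta$. It is invariant under conjugation. We use the same notation for a compact group $K$ and a finite subset $S$ of its unitary dual $\widehat{K}$.

The \textbf{upper asymptotic density} of $A \subset \Gamma$ along a sequence $(T_n)$ of finite sets is
\[
\overline{d}_{(T_n)}(A) = \varlimsup_n \frac{|A \cap T_n|}{|T_n|}.
\]
When $\Gamma$ is amenable, its supremum over left F\o lner sequences is the \textbf{upper Banach density} $d^*(A)$. We call $(T_n)$ \textbf{ergodic} if, in every unitary representation $\pi$, the averages of $\pi(\gamma)$ over $\gamma \in T_n$ converge weakly to the projection onto the invariant vectors. Left F\o lner sequences have this property, and so do some much sparser sequences. In a finite group one may take $T_n = \Gamma$. We write
\[
\cL(t) = 1 + \log(1/t), \quad \textrm{for $0 < t \leq 1$}.
\]
The letter $C$ denotes absolute constants, not always the same, and the constants implied by $O(\cdot)$ are absolute. \\

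Bogolio\`uboff \cite{Bog} proved that if $B \subset \bZ$ has density $\beta$, then $B-B+B-B$ contains a Bohr set whose rank and radius depend only on $\beta$. By an example of K\v{r}\'{\i}\v{z} \cite{Kriz}, two summands do not suffice. Hegyv\'ari and Ruzsa \cite{HR} found a translate of a Bohr set in $B+B-B$ and asked for bounds. These were supplied by Bj\"orklund and Griesmer \cite[Theorem 1.1]{BG}: if $\Gamma$ is amenable, $A$ has upper density $\alpha$ along an ergodic sequence and $d^*(B) = \beta$, then, for some $a_o \in A$,
\begin{equation}
\label{eq_BG}
ABB^{-1} \supset a_o U_{S,\beta/2} \quad \textrm{with} \quad |S| \leq \frac{17(1-\alpha^2)}{d_\Gamma \alpha^2\beta^2},
\end{equation}
where $d_\Gamma$ is the least dimension of a non-trivial unitary representation. For general groups we know of no improvement of \eqref{eq_BG}. Related qualitative results appear in \cite{Con,CP}.

Much more is known for finite abelian groups. Write $L = \cL(\beta)$. For \emph{four} summands, Sanders \cite{San} obtained rank $O(L^4)$ by combining the almost-periodicity method of Croot and Sisask \cite{CS} with Chang's lemma \cite{Ch}. This was recently lowered to $O(L^3)$, with radius of order $L^{-3}$, by Fei \cite{Fei} and by Hosseini, Kelley and Lovett \cite{HKL}. In $\bF_2^n$, codimension $O(L^2)$ is available if one allows eight summands \cite{HKL} or twelve \cite{PRS}. For \emph{three} summands, the first polylogarithmic bound is due to Kelley and Meka \cite{KM}, who found an affine subspace of codimension $O(L^9)$ in $B+B+B$ over finite fields. Bloom and Sisask \cite{BS} reduced the exponent to $7$. Raghavan's refinement \cite{Rag} of the underlying density increment, which is written for three-term progressions, ends at rank $O(L^5)$. \\

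Our first theorem gives rank $O(L^3 \log 2L)$ for three factors of equal density, in every amenable group.

\begin{theorem}
\label{thm_comb}
Let $(T_n)$ be an ergodic sequence in a discrete amenable group $\Gamma$, and let $A, B \subset \Gamma$ satisfy
\[
\overline{d}_{(T_n)}(A) = \alpha > 0 \qand d^*(B) = \beta > 0.
\]
Then there are $a_o \in A$ and $S \subset \FD \setminus \{[\id]\}$ such that
\[
ABB^{-1} \supset a_o \, U_{S,1} \qand |S| \leq C \, \cL(\alpha) \, \cL(\beta)^2 \log\big(2\cL(\beta)\big).
\]
\end{theorem}

For four factors, the method lowers the exponent $3$ of \cite{Fei,HKL} to $2+o(1)$.

\begin{theorem}
\label{thm_four}
Let $\Gamma$ be a discrete amenable group and let $B \subset \Gamma$ satisfy $d^*(B) = \beta > 0$. Then there is $S \subset \FD \setminus \{[\id]\}$ such that
\[
BB^{-1}BB^{-1} \supset U_{S,1} \qand |S| \leq C \, \cL(\beta)^2 \log\big(2\cL(\beta)\big).
\]
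\end{theorem}

\begin{remark}
In $\bF_p^n$, the set $U_{S,1}$ contains a subspace of codimension at most $|S|$, so both theorems give codimension bounds which are independent of $p$. The bound $O(\cL(\beta))$ of the polynomial Bogolyubov conjecture is not reached.

The factor $1/d_\Gamma$ in \eqref{eq_BG} cannot be kept in a polylogarithmic bound. Indeed, let $\Gamma$ be the alternating group on $n \geq 7$ letters and let $A = B$ be a point stabilizer. Then $\alpha = \beta = 1/n$ and $d_\Gamma = n-1$, while $S$ must be non-empty.
\end{remark}

As in \cite{BG}, there is a dynamical version, which does not need amenability. Since $\nu(AB \cap \gamma B) \geq \nu(aB \cap \gamma B)$ for $a \in A$, the choice $\eps = 1 - r/\beta$ below gives a polylogarithmic form of \cite[Theorem 1.3]{BG}.

\begin{theorem}
\label{thm_erg}
Let $(T_n)$ be an ergodic sequence in a discrete group $\Gamma$, which acts on a probability space $(Y,\nu)$ preserving the measure. Let $A \subset \Gamma$ and a measurable set $B \subset Y$ satisfy
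\[
\overline{d}_{(T_n)}(A) = \alpha > 0 \qand \nu(B) = \beta > 0.
\]
Then, for every $0 < \eps \leq 1$, there are $a_o \in A$ and $S \subset \FD \setminus \{[\id]\}$ with
\[
|S| \leq C \eps^{-2} \, \cL(\alpha) \, \cL(\beta)^2 \log\big(2\cL(\beta)/\eps\big)
\]
such that
\[
\big\{ \gamma \in \Gamma \, : \, \nu(aB \cap \gamma B) > (1-\eps)\beta^2 \enskip \textrm{for some $a \in A$} \big\} \supset a_o \, U_{S,1}.
\]
\end{theorem}

\begin{remark}
The dependence on $\alpha$ in Theorem \ref{thm_erg} is optimal, as the usual Hamming ball example shows (compare \cite{Wolf}). Let $n$ be odd, $\Gamma = Y = \{\pm 1\}^n$, $A = \{(1,\ldots,1)\}$, $B = \{ y : \sum y_i > 0 \}$ and $\eps = 1/2$. Suppose that $\gamma$ has $j \leq n/17$ coordinates equal to $1$. Let $X$ be the sum of the $y_i$ over these coordinates and $X'$ the sum over the others. Then
\[
\nu(B \cap \gamma B) = \nu(X > |X'|) \leq \frac{\bE \max(X,0)}{\sqrt{n-j}} \leq \frac{1}{2}\sqrt{\frac{j}{n-j}} \leq \frac{\beta^2}{2}.
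\]
The set $U_{S,1}$ is a subgroup of index at most $2^{|S|}$, so it has an element with at most $|S|$ coordinates equal to $1$. Hence $|S| > \frac{1}{17}\log_2(1/\alpha)$.
\end{remark}

All three theorems come from one statement about compact groups. Let $K$ be a compact metrizable group with Haar probability measure $m$, and let $(Y,\nu)$ be a probability space. Let $\cV \subset L^2(\nu)$ be a closed subspace containing the constants, and let $\theta$ be a strongly continuous unitary representation of $K$ on $\cV$ which fixes the constants. We say that $v \in \cV$ is \textbf{admissible of mean $\beta$} if
\[
\int_Y v \, d\nu = \beta \qand 0 \leq \theta(k)v \leq 1 \enskip \textrm{for all $k \in K$}.
\]
These pointwise bounds are essential to our proof, whereas \cite[Theorem 1.5]{BG} applies to arbitrary unitary representations.

\begin{theorem}
\label{thm_cpt}
Let $v$ be admissible of mean $\beta > 0$, and let $0 < \eps, \eta \leq 1$. Then there are a Borel probability measure $\zeta \ll m$ and a set $S \subset \widehat{K} \setminus \{[\id]\}$ with
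\[
|S| \leq C \eps^{-2} \, \cL(\eta) \, \cL(\beta)^2 \log\big(2\cL(\beta)/\eps\big)
\]
such that, for every $g \in U_{S,1}$,
\begin{equation}
\label{eq_cpt}
(\zeta \otimes \zeta)\big\{ (z,z') \, : \, \langle \theta(z)v, \theta(z'g)v \rangle \leq (1-\eps)\beta^2 \big\} \leq \eta.
\end{equation}
\end{theorem}

The proof has no density increment. We choose a single vector $w$ at which an operator from $L^2(\nu)$ to $L^q(K)$ attains its norm. The extremal property of $w$ forces the correlations of $v$ to concentrate, and it also forces $w$ to have many almost-periods.

\subsection{Organization of the paper}

Section \ref{sec:deduce} derives Theorems \ref{thm_comb}, \ref{thm_four} and \ref{thm_erg} from Theorem \ref{thm_cpt}. Section \ref{sec:outline} introduces the extremal vector and reduces Theorem \ref{thm_cpt} to three propositions, whose proofs occupy Sections \ref{sec:conc}, \ref{sec:vol} and \ref{sec:bohr}.

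\section{Proof of Theorems \ref{thm_comb}, \ref{thm_four} and \ref{thm_erg} assuming Theorem \ref{thm_cpt}}
\label{sec:deduce}

\subsection{Passing to a compact group}

This step follows \cite[Section 4]{BG}. Assume the hypotheses of Theorem \ref{thm_erg}, and let $\pi$ be the representation of $\Gamma$ on $L^2(\nu)$. Let $\cH_o$ be the space of vectors with precompact orbit. It coincides with the closed span of the finite-dimensional subrepresentations, and $\cH_o^\perp \otimes \overline{\cH_o^\perp}$ has no non-zero invariant vectors (see \cite[Chapter 2]{KL}).

Write $\chi_B = v + v'$ with $v \in \cH_o$ and $v' \perp \cH_o$. Composing $v$ with the nearest-point map $\mathbb{C} \to [0,1]$ gives an element of $\cH_o$ which is at least as close to $\chi_B$ as $v$ is. Therefore $0 \leq v \leq 1$. Let $\cV \subset \cH_o$ be the closed span of $\pi(\Gamma)v$ and the constants. It is separable, so the strong closure $K$ of $\pi(\Gamma)|_{\cV}$ is a compact metrizable group. Let $\theta$ be the action of $K$ on $\cV$, and let $\iota : \Gamma \to K$ be the natural homomorphism. Then $v$ is admissible of mean $\beta$. Since $\iota$ has dense image, composition with $\iota$ embeds $\widehat{K}$ in $\FD$.

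Choose a weak*-cluster point $\lambda \in \ell^\infty(\Gamma)^*$ of the averages over $T_n$ such that $\lambda(\chi_A) = \alpha$. By ergodicity and the Peter--Weyl theorem, $\lambda(f \circ \iota) = \int f \, dm$ for all $f \in C(K)$. The positive functional $f \mapsto \lambda(\chi_A \cdot f \circ \iota)$ is thus dominated by $m$. Hence there is a Borel function $\rho : K \to [0,1]$ such that
\begin{equation}
\label{eq_rho}
\int \rho \, dm = \alpha \qand \lambda(\chi_A \cdot f \circ \iota) = \int f\rho \, dm, \quad \textrm{for all $f \in C(K)$}.
\end{equation}
For $\gamma \in \Gamma$, set
\[
f_\gamma(k) = \max\big\{0, \langle \theta(k)v,\theta(\iota(\gamma))v \rangle - (1-\eps)\beta^2\big\}
\qand
E_\gamma(a) = \big|\langle \pi(a)v',\pi(\gamma)v' \rangle\big|.
\]
Ergodicity, applied in $\cH_o^\perp \otimes \overline{\cH_o^\perp}$, gives $\lambda(E_\gamma^2) = 0$, and so $\lambda(E_\gamma) = 0$. Expanding $\langle \pi(a)\chi_B,\pi(\gamma)\chi_B \rangle$, we also see that
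\begin{equation}
\label{eq_transfer}
f_\gamma(\iota(a)) > E_\gamma(a) \quad \Longrightarrow \quad \nu(aB \cap \gamma B) > (1-\eps)\beta^2.
\end{equation}

\subsection{Proof of Theorem \ref{thm_erg}}

Take $\zeta$ and $S$ from Theorem \ref{thm_cpt} with $\eta = \alpha/2$. Since $\zeta \ll m$, the function
\[
H(k) = \iint \rho(k z'^{-1} z) \, d\zeta(z) \, d\zeta(z')
\]
is continuous. Moreover,
\[
\int H\rho \, dm = \int \Big( \int \rho(kz) \, d\zeta(z) \Big)^2 dm(k) \geq \alpha^2.
\]
By \eqref{eq_rho}, there is $a_o \in A$ with $H(\iota(a_o)) > \alpha/2$.

Let $\gamma \in a_o U_{S,1}$ and put $g = \iota(a_o^{-1}\gamma)$. Let $z, z'$ be independent with law $\zeta$, and put $k = \iota(a_o)z'^{-1}z$. Then $k^{-1}\iota(\gamma) = z^{-1}z'g$, so by \eqref{eq_cpt} the event $f_\gamma(k) = 0$ has probability at most $\alpha/2$. On the other hand, $\rho \leq 1$ and $\bE \rho(k) > \alpha/2$. Hence $f_\gamma(k)\rho(k) > 0$ with positive probability. As the law of $k$ is absolutely continuous,
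\[
\lambda(\chi_A \cdot f_\gamma \circ \iota) = \int f_\gamma \rho \, dm > 0 = \lambda(E_\gamma).
\]
So $f_\gamma(\iota(a)) > E_\gamma(a)$ for some $a \in A$, and \eqref{eq_transfer} completes the proof.

\subsection{Proof of Theorems \ref{thm_comb} and \ref{thm_four}}

There is a left-invariant mean on $\Gamma$ which gives $B$ mass $d^*(B) = \beta$. View it as an invariant measure $\nu$ on the Stone--\v{C}ech compactification $Y$ of $\Gamma$, and identify $B$ with its closure in $Y$. Then $\nu(aB \cap \gamma B) > 0$ implies $\gamma \in aBB^{-1}$. Thus Theorem \ref{thm_comb} follows from Theorem \ref{thm_erg} with $\eps = 1$.

For Theorem \ref{thm_four}, use the construction above with $A = \Gamma$, a left F\o lner sequence $(T_n)$ and $\eps = 1$. Apply Theorem \ref{thm_cpt} with $\eta = 1/3$, and let $\gamma \in U_{S,1}$. Some pair $(z,z')$ lies outside the exceptional set in \eqref{eq_cpt} both for $g = 1$ and for $g = \iota(\gamma)$. The continuous function $f = \min(f_1,f_\gamma)$ is then positive at $z'^{-1}z$, so $\lambda(f \circ \iota) > 0$. Hence $f(\iota(a)) > E_1(a) + E_\gamma(a)$ for some $a \in \Gamma$. By \eqref{eq_transfer}, $aB$ meets both $B$ and $\gamma B$, and therefore $\gamma \in aBB^{-1} \subset BB^{-1}BB^{-1}$.

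\section{An outline of the proof of Theorem \ref{thm_cpt}}
\label{sec:outline}

Write $v_x = \theta(x)v$. The vector $(v+\beta)/2$ is also admissible of mean $\beta$, and its correlations are $(\langle v_x,v_{x'} \rangle + 3\beta^2)/4$. Theorem \ref{thm_cpt} for this vector, with $\eps/4$ in place of $\eps$, implies the theorem for $v$. From now on we may therefore assume that
\begin{equation}
\label{eq_floor}
\beta/2 \leq v_x \leq 1, \quad \textrm{for all $x \in K$}.
\end{equation}

Let $q \geq 2$ be a parameter, and put
\[
\ell = 2\cL(\beta) \qand \kappa = \ell/q.
\]
Consider the operator
\[
\Lambda : L^2(\nu) \to L^q(m), \qquad (\Lambda\xi)(x) = \langle \xi,v_x \rangle,
\]
and let $N$ be its norm. Since $\Lambda 1 = \beta$, we have $N \geq \beta$. By the Arzel\`a--Ascoli theorem, $\Lambda$ is compact, so its norm is attained at a unit vector $w$. Since $|\Lambda\xi| \leq \Lambda|\xi|$, we may take $w \geq 0$. Since $\Lambda$ vanishes on $\cV^\perp$, we have $w \in \cV$. We call $w$ the \textbf{extremal vector}, and define
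\[
F = \Lambda w, \qquad \phi = (F/N)^q, \qquad d\mu = \phi \, dm.
\]
Thus $\mu$ is a probability measure. By \eqref{eq_floor}, $\frac{\beta}{2}\|w\|_1 \leq F \leq \|w\|_1 \leq 1$. In particular $\|w\|_1 \geq N \geq \beta$, and so
\begin{equation}
\label{eq_Fbounds}
e^{-\ell} \leq F \leq 1.
\end{equation}

For $s \in K$, put $w_s = \theta(s)w$, and let $F_s$, $\phi_s$ and $\mu_s$ be the left translates of $F$, $\phi$ and $\mu$, so that $F_s(x) = F(s^{-1}x) = (\Lambda w_s)(x)$. We have $\Lambda|w_s| \geq F_s$ and $\|F_s\|_q = N$, so $\Lambda|w_s| = \Lambda w_s$. By \eqref{eq_floor}, this forces $w_s \geq 0$. In particular, all the inner products in Sections \ref{sec:conc} and \ref{sec:vol} are real. Set
\[
|t|_w = \|\theta(t)w - w\| \qand W_\delta = \big\{ t \in K \, : \, |t|_w \leq \delta \big\}.
\]
Then $W_\delta^{-1} = W_\delta$ and $W_\delta W_{\delta'} \subset W_{\delta+\delta'}$. Finally, define the normalized correlations
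\[
R_t(x,x') = \frac{\langle v_x,v_{tx'} \rangle}{F(x)F(x')}.
\]

The first proposition says that $R_t$ is very likely to be close to $1$ when $t$ is an almost-period of $w$.

\begin{proposition}
\label{prop_conc}
For every even integer $2 \leq p \leq 1/\kappa$ and every $t \in K$,
\[
\|R_t - 1\|_{L^p(\mu \otimes \mu)} \leq 2|t|_w^2 + 2e^4\sqrt{p\kappa}.
\]
\end{proposition}

The second, which is the heart of the paper, provides almost-periods at every scale.

\begin{proposition}
\label{prop_vol}
There is an absolute constant $\kappa_o > 0$ such that if $\kappa \leq \kappa_o$, then
\[
m(W_\delta) \geq \Big(\frac{\delta}{2\ell}\Big)^{Cq\ell}, \quad \textrm{for all $0 < \delta \leq 1$}.
\]
\end{proposition}

The third takes the place of Chang's lemma. It uses no property of the unit vector $w$ other than $\langle \theta(t)w,w \rangle \geq 0$ for all $t \in K$.

\begin{proposition}
\label{prop_bohr}
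Let $0 < \delta \leq 1$ and $D \geq 1$, and suppose that $m(W_{\delta/500}) \geq e^{-D}$. Then there is $S \subset \widehat{K} \setminus \{[\id]\}$ with $|S| \leq CD$ and $U_{S,1} \subset W_\delta$.
\end{proposition}

Several ingredients come from earlier work. The proof of Proposition \ref{prop_conc} adapts the sifting and unbalancing arguments of Kelley and Meka \cite{KM}. Extremality plays a role like that of the maximal chain in Raghavan's iterated sifting \cite{Rag}, and a different variational choice of measure is made in \cite{HKL}. In Proposition \ref{prop_vol}, the idea of locating a translate from random samples goes back to \cite{CS}; see also \cite{Fei}. We analyse the samples using the identity behind the pinning lemma of Montanari \cite{Mon} and Raghavendra and Tan \cite{RT}, and a Hellinger bound for mutual information of the kind used by Haussler and Opper \cite{HO}. Proposition \ref{prop_bohr} rests on the symmetrization argument of Vapnik and Chervonenkis \cite{VC}. The choice of radius in \eqref{eq_regular} below is a crude form of Bourgain's regularization \cite{Bou}.

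\subsection{Proof of Theorem \ref{thm_cpt} assuming Propositions \ref{prop_conc}, \ref{prop_vol} and \ref{prop_bohr}}

Let $p$ be the least even integer with $3e^{-p/2} \leq \eta$, so that $2 \leq p \leq C\cL(\eta)$. Put
\[
q = C_o \eps^{-2} p\ell \qand r = \sqrt{\eps}/24.
\]
Here $C_o \geq 12$ is an absolute constant, so large that $\kappa \leq \kappa_o$ and $2e^4\sqrt{p\kappa} \leq \eps/72$.

Let $t \in W_{2r}$. Proposition \ref{prop_conc} gives $\|R_t - 1\|_p \leq \eps/36$, so $R_t > 1 - \eps/12$ outside a set of $(\mu \otimes \mu)$-measure at most $3^{-p}$. By the definition of $\mu$,
\[
\mu\big\{ F \leq (1-\eps/12)N \big\} \leq (1-\eps/12)^q \leq e^{-p}.
\]
Let $\mathcal{E} = \{ k \in K : \langle v,v_k \rangle \leq (1-\eps)\beta^2 \}$. Since $N \geq \beta$, these estimates show that
\begin{equation}
\label{eq_bad}
(\mu \otimes \mu)\big\{ (x,x') \, : \, x^{-1}tx' \in \mathcal{E} \big\} \leq 3e^{-p}, \quad \textrm{for all $t \in W_{2r}$}.
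\end{equation}

By Proposition \ref{prop_vol}, there is a positive integer $n \leq C\eps^{-2}\ell^2\log(2\ell/\eps)$ such that $m(W_{r/2}) \geq e^{-np/2}$. Put $\delta = r/(2n)$. By the pigeonhole principle, one of the radii $c = r/2 + i\delta$, with $0 \leq i < n$, satisfies
\begin{equation}
\label{eq_regular}
m(W_{c+\delta}) \leq e^{p/2} \, m(W_c).
\end{equation}
Note that $\log(1/\delta) \leq C\log(2\ell/\eps)$. Propositions \ref{prop_vol} and \ref{prop_bohr} therefore yield a set $S \subset \widehat{K} \setminus \{[\id]\}$ with
\[
U_{S,1} \subset W_\delta \qand |S| \leq Cq\ell\log(2\ell/\eps),
\]
which is the required bound on the rank.

Let $t,t'$ be uniform on $W_c$ and let $x,x'$ have law $\mu$, all four being independent. Let $\zeta$ be the law of $tx$, which is absolutely continuous. For $g \in U_{S,1}$, we have
\[
(tx)^{-1}(t'x')g = x^{-1}t^{-1}t''x', \quad \textrm{where $t'' = t' \cdot x'gx'^{-1}$}.
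\]
Since $x'gx'^{-1} \in U_{S,1} \subset W_\delta$, the conditional law of $t''$ given $(t,x,x')$ is uniform on a subset of $W_{c+\delta}$ of measure $m(W_c)$. By \eqref{eq_regular}, this law is at most $e^{p/2}$ times the uniform law on $W_{c+\delta}$. As $W_c^{-1}W_{c+\delta} \subset W_{2r}$, it follows from \eqref{eq_bad} that $(tx)^{-1}(t'x')g \in \mathcal{E}$ with probability at most $3e^{-p/2} \leq \eta$. This is \eqref{eq_cpt}.

\section{Proof of Proposition \ref{prop_conc}}
\label{sec:conc}

We begin with a moment bound. We state it for a general density, since Section \ref{sec:vol} needs it for mixtures of translates of $\phi$.

\begin{lemma}
\label{lem_moment}
Let $\psi$ be a probability density on $K$ such that $G = N\psi^{1/q}$ satisfies $G \geq e^{-\ell}$, and put
\[
R^\psi(x,x') = \frac{\langle v_x,v_{x'} \rangle}{G(x)G(x')}.
\]
Then, for every integer $j \geq 0$,
\[
M_j := \iint R^\psi(x,x')^j \, \psi(x)\psi(x') \, dm(x) \, dm(x') \leq e^{\kappa j(j-1)}.
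\]
\end{lemma}

\begin{proof}
Since $x \mapsto v_x$ is continuous, we can choose a jointly measurable version $v_x(y)$ with values in $[0,1]$. For $\mathbf{y} \in Y^j$, let
\[
\Phi_{\mathbf{y}}(x) = \prod_{i=1}^j \frac{v_x(y_i)}{G(x)} \in [0,e^{j\ell}].
\]
Let $q'$ be the exponent conjugate to $q$, so that $\psi/G = \psi^{1/q'}/N$. By Fubini's theorem,
\begin{align*}
M_j &= \int_{Y^j} \Big( \int \Phi_{\mathbf{y}} \psi \, dm \Big)^2 d\nu^{\otimes j}(\mathbf{y}), \\
M_{j+1} &= \frac{1}{N^2} \int_{Y^j} \Big\| \int \Phi_{\mathbf{y}}(x) \psi(x)^{1/q'} v_x \, dm(x) \Big\|^2 d\nu^{\otimes j}(\mathbf{y}).
\end{align*}
The vector in the second line is $\Lambda^*(\Phi_{\mathbf{y}}\psi^{1/q'})$, and $\Lambda^* : L^{q'}(m) \to L^2(\nu)$ has norm $N$. Furthermore,
\[
\|\Phi_{\mathbf{y}}\psi^{1/q'}\|_{q'} = \Big( \int \Phi_{\mathbf{y}}^{q'} \psi \, dm \Big)^{1/q'} \leq e^{j\ell/q} \Big( \int \Phi_{\mathbf{y}} \psi \, dm \Big)^{1/q'}.
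\]
Jensen's inequality now gives $M_{j+1} \leq e^{2j\kappa}M_j^{1/q'}$. Since $M_0 = 1$, the lemma follows by induction.
\end{proof}

Define
\[
u_x = \frac{v_x}{F(x)} - w \qand Z(x,x') = \langle u_x,u_{x'} \rangle.
\]
Then $u_x \perp w$, so $R^\phi = 1 + Z$. Every moment of $Z$ under $\mu \otimes \mu$ is non-negative, because
\[
\iint Z^i \, d\mu \, d\mu = \|\Xi_i\|^2, \quad \textrm{where $\Xi_i = \int u_x^{\otimes i} \, d\mu(x)$}.
\]
Take $j = \lceil \sqrt{p/\kappa} \rceil$, so that $p \leq j \leq 2\sqrt{p/\kappa}$. Apply Lemma \ref{lem_moment} with $\psi = \phi$, and keep one term of the binomial expansion of $(1+Z)^j$. This gives
\[
(j/p)^p \, \|Z\|_p^p \leq \binom{j}{p}\|Z\|_p^p \leq e^{\kappa j^2} \leq e^{4p},
\]
and hence
\begin{equation}
\label{eq_Z}
\|Z\|_{L^p(\mu \otimes \mu)} \leq e^4\sqrt{p\kappa}.
\end{equation}
For real $\xi \in L^2(\nu)$, the $p$-th moments of $\langle u_x,\xi \rangle$ and $\langle u_x,\theta(t)u_{x'} \rangle$ are $\langle \Xi_p,\xi^{\otimes p} \rangle$ and $\langle \Xi_p,\theta(t)^{\otimes p}\Xi_p \rangle$ respectively. By the Cauchy--Schwarz inequality,
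\begin{equation}
\label{eq_cross}
\|\langle u_x,\xi \rangle\|_{L^p(\mu)} \leq \|Z\|_p^{1/2}\|\xi\| \qand \|\langle u_x,\theta(t)u_{x'} \rangle\|_{L^p(\mu \otimes \mu)} \leq \|Z\|_p.
\end{equation}
Finally, expanding $R_t(x,x') = \langle w + u_x,\theta(t)(w + u_{x'}) \rangle$ gives
\[
R_t(x,x') - 1 = -\tfrac{1}{2}|t|_w^2 + \langle u_x,w_t - w \rangle + \langle w_{t^{-1}} - w,u_{x'} \rangle + \langle u_x,\theta(t)u_{x'} \rangle.
\]
By \eqref{eq_cross},
\[
\|R_t - 1\|_p \leq \tfrac{1}{2}|t|_w^2 + 2|t|_w\|Z\|_p^{1/2} + \|Z\|_p \leq 2|t|_w^2 + 2\|Z\|_p,
\]
and \eqref{eq_Z} completes the proof of Proposition \ref{prop_conc}.

\section{Proof of Proposition \ref{prop_vol}}
\label{sec:vol}

Suppose that $s \in K$ is unknown and that we observe independent samples from $\mu_s$. By the inequality of arithmetic and geometric means and the definition of $N$,
\begin{equation}
\label{eq_overlap}
\int \sqrt{\phi_s\phi_{s'}} \, dm \leq \int \Big( \frac{F_s + F_{s'}}{2N} \Big)^q dm \leq \Big\| \frac{w_s + w_{s'}}{2} \Big\|^q \leq e^{-q|s^{-1}s'|_w^2/8}.
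\end{equation}
So the samples soon locate $w_s$ accurately. We shall show that they nevertheless carry little information about $s$, which is only possible if $W_\delta$ is large.

\subsection{Mutual information}

For probability densities $P$ and $Q$, let $\mathbf{D}(P\|Q) = \int P\log(P/Q)$. We use two standard consequences of Jensen's inequality: for bounded $h$,
\begin{equation}
\label{eq_standard}
\int hP \leq \mathbf{D}(P\|Q) + \log\int e^hQ \qand \int \big(\sqrt{P} - \sqrt{Q}\big)^2 \leq \mathbf{D}(P\|Q).
\end{equation}
Mutual information is denoted by $\MI$.

Let $\omega$ be a bounded probability density on $K$, with translates $\omega_s(x) = \omega(s^{-1}x)$. Given a Borel probability measure $\tau$ on $K$, let $s$ have law $\tau$. Given $s$, let $x_1,x_2,\ldots$ be independent with density $\omega_s$. Write
\[
\overline{\omega} = \int \omega_s \, d\tau(s), \qquad P = \int \omega_s \otimes \omega_s \, d\tau(s), \qquad Q = \overline{\omega} \otimes \overline{\omega},
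\]
and define
\[
J_\omega(\tau) = \MI(s;x_1) = \bE\log\frac{\omega_s(x_1)}{\overline{\omega}(x_1)} \qand I_\omega(\tau) = \MI(x_1;x_2) = \mathbf{D}(P\|Q).
\]
Both quantities lie between $0$ and $\log\|\omega\|_\infty$.

\begin{lemma}
\label{lem_pin}
Let $E \subset K$ be a closed set, and let $M > 0$ and $b \geq 0$. Suppose that
\[
J_\omega(\tau)^2 \leq M\big(I_\omega(\tau) + b\big)
\]
for every probability measure $\tau$ on $E$. Then, for every such $\tau$ and every $n \geq 1$,
\[
\iint \Big( \int \sqrt{\omega_s\omega_{s'}} \, dm \Big)^n d\tau(s) \, d\tau(s') \geq (en)^{-M}e^{-n\sqrt{Mb}}.
\]
\end{lemma}

\begin{proof}
Put $J_k = \MI(s;x_{k+1} \mid x_1,\ldots,x_k)$ for $k \geq 0$. The samples are independent and identically distributed given $s$. Expanding $\MI(s,x_{k+1};x_{k+2} \mid x_1,\ldots,x_k)$ by the chain rule in the two possible orders therefore gives
\[
J_k - J_{k+1} = \MI(x_{k+1};x_{k+2} \mid x_1,\ldots,x_k) \geq 0.
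\]
Let $\tau_k$ be the conditional law of $s$ given $x_1,\ldots,x_k$. It is a random probability measure on $E$, and we have $J_k = \bE J_\omega(\tau_k)$ and $J_k - J_{k+1} = \bE I_\omega(\tau_k)$. By the hypothesis and Jensen's inequality,
\[
J_k^2 \leq M(J_k - J_{k+1}) + Mb.
\]
Put $y_k = J_k - \sqrt{Mb}$. The case $k = 0$ gives $y_0 \leq M$. If $y_{k+1} > 0$, then
\[
y_ky_{k+1} \leq y_k^2 \leq J_k^2 - Mb \leq M(y_k - y_{k+1}),
\]
so $1/y_{k+1} \geq 1/y_k + 1/M$. Hence $y_k \leq M/(k+1)$ for all $k$, and
\[
\MI(s;x_1,\ldots,x_n) = \sum_{k<n} J_k \leq M\log(en) + n\sqrt{Mb}.
\]
Now let $\Omega_s = \omega_s^{\otimes n}$ and $\overline{\Omega} = \int \Omega_s \, d\tau(s)$. By the inequalities of Jensen and Cauchy--Schwarz,
\[
e^{-\MI(s;x_1,\ldots,x_n)/2} \leq \iint \sqrt{\overline{\Omega}\,\Omega_s} \, dm^{\otimes n} \, d\tau(s) \leq \Big\| \int \sqrt{\Omega_s} \, d\tau(s) \Big\|_{L^2(m^{\otimes n})}.
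\]
The square of the right hand side is the double integral in the lemma.
\end{proof}

\subsection{Two information inequalities}

We verify the hypothesis of Lemma \ref{lem_pin} twice: first on all of $K$ with $b = 1$, and then on a small ball with $b = 0$. The reason is the same in both cases. If one sample is informative about $s$, then the kernel of Lemma \ref{lem_moment} is large on pairs of samples. That lemma prevents it from being large on independent pairs, so the two samples must be correlated.

From here on, $\kappa$ is assumed to be smaller than a suitable absolute constant. Note that $1/q \leq \kappa \leq \sqrt{\kappa}$. Given $\tau$, put
\[
\psi = \int \phi_s \, d\tau(s), \qquad G = N\psi^{1/q} = \Big( \int F_s^q \, d\tau(s) \Big)^{1/q}, \qquad g_s = \frac{F_s}{G} = \Big(\frac{\phi_s}{\psi}\Big)^{1/q}.
\]
By \eqref{eq_Fbounds}, Lemma \ref{lem_moment} applies to $\psi$. For all $s,s' \in K$, we have
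\begin{equation}
\label{eq_g}
e^{-\ell} \leq g_s \leq e^{\ell} \qand \int g_s^{-q} \, d\mu_s = 1,
\end{equation}
as well as
\begin{equation}
\label{eq_factor}
R^\psi(x,x') = g_s(x) \, g_{s'}(x') \, R_{s^{-1}s'}(s^{-1}x,s'^{-1}x').
\end{equation}

For the first inequality we discard some atypical samples. By \eqref{eq_Z} with $p = 2$, the set where $|Z| > 1/2$ has $(\mu \otimes \mu)$-measure at most $1/8$. Hence
\[
K_o = \big\{ x \in K \, : \, \mu\{ x' : |Z(x,x')| > 1/2 \} \leq 1/4 \big\}
\]
satisfies $\mu(K_o) \geq 1/2$. Let $\phi^o = \phi\chi_{K_o}/\mu(K_o)$, so that $\phi^o \leq 2\phi$.

\begin{lemma}
\label{lem_global}
There is an absolute constant $C_1 \geq 1$ such that, for every probability measure $\tau$ on $K$,
\[
J_{\phi^o}(\tau)^2 \leq C_1q\ell \, \big(I_{\phi^o}(\tau) + 1\big).
\]
\end{lemma}

\begin{proof}
Sample with $\omega = \phi^o$, and abbreviate the two quantities to $J$ and $I$. Let $\log^+$ and $\log^-$ denote the positive and negative parts of the logarithm. Since $\mathbf{D}(\overline{\omega}\|\psi) \geq 0$ and $\omega_s \leq 2\phi_s$,
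\[
J \leq \bE\log\frac{\omega_s(x_1)}{\psi(x_1)} \leq \log 2 + q\,\bE\log^+ g_s(x_1).
\]
By \eqref{eq_g}, we also have $q\,\bE\log^- g_s(x_1) \leq \bE\, g_s(x_1)^{-q} \leq 2$.

Put $Z' = Z(s^{-1}x_1,s^{-1}x_2)$, so that $\bE|Z'| \leq 4\|Z\|_2 \leq C\sqrt{\kappa}$. Let $\chi$ be the indicator of the event $|Z'| \leq 1/2$. By the choice of $K_o$ and the symmetry of $Z$, we have $\bE[\chi \mid s,x_i] \geq 1/2$ for $i = 1,2$. By \eqref{eq_factor}, $R^\psi(x_1,x_2) = g_s(x_1)g_s(x_2)(1+Z')$, and thus
\[
\log^+ R^\psi(x_1,x_2) \geq \chi\log g_s(x_1) + \chi\log g_s(x_2) - 2|Z'|.
\]
Taking expectations, we obtain
\begin{align*}
\bE\log^+ R^\psi(x_1,x_2)
&\geq \bE\log^+ g_s(x_1) - 2\,\bE\log^- g_s(x_1) - C\sqrt{\kappa} \\
&\geq J/q - C\sqrt{\kappa}.
\end{align*}
On the other hand, $Q \leq 4\,\psi \otimes \psi$. So, for every integer $j \geq 1$, the first inequality in \eqref{eq_standard} and Lemma \ref{lem_moment} give
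\[
j\,\bE\log^+ R^\psi(x_1,x_2) \leq I + \log\big(1 + 4e^{\kappa j^2}\big) \leq I + 2 + \kappa j^2.
\]
Choosing $j = \lceil \sqrt{(I+2)/\kappa} \rceil$, we get $J/q \leq C\sqrt{\kappa(I+1)}$. Since $q^2\kappa = q\ell$, the lemma follows.
\end{proof}

Define $\delta_o > 0$ by
\[
\delta_o^2 = 32\sqrt{C_1\kappa}.
\]
We take $\kappa$ so small that $4\delta_o \leq 1/e$ and $q/6 \geq \ell + 2$.

\begin{lemma}
\label{lem_local}
There is an absolute constant $C_2 \geq C_1$ such that, for every probability measure $\tau$ on $W_{\delta_o}$,
\[
J_{\phi}(\tau)^2 \leq C_2q\ell \, I_{\phi}(\tau).
\]
\end{lemma}

\begin{proof}
Sample with $\omega = \phi$, and again write $J$ and $I$. We first claim that
\begin{equation}
\label{eq_gclose}
\|g_s - 1\|_{L^6(\mu_s)} \leq C\sqrt{\kappa}, \quad \textrm{for all $s \in W_{\delta_o}$}.
\end{equation}
By \eqref{eq_g}, $\mu_s\{g_s \leq 1-y\} \leq e^{-qy}$ for $y > 0$, so the negative part of $g_s - 1$ has norm at most $C/q$. For the positive part, put
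\[
\xi = \int (w - w_{s^{-1}s'}) \, d\tau(s') \qand X(x) = \frac{\langle v_x,\xi \rangle}{F(x)} = \langle w,\xi \rangle + \langle u_x,\xi \rangle.
\]
Then $\|\xi\| \leq 2\delta_o$ and $0 \leq \langle w,\xi \rangle \leq 2\delta_o^2$. From \eqref{eq_Z} and \eqref{eq_cross} with $p = 6$, and from the definition of $N$, we get
\[
\|X\|_{L^6(\mu)} \leq C\sqrt{\kappa} \qand \|X\|_{L^q(\mu)} = \frac{\|\Lambda\xi\|_q}{N} \leq 2\delta_o.
\]
Since $G \geq \int F_{s'} \, d\tau(s')$, we have $1/g_s(sx) \geq 1 - X(x)$. Hence $g_s(sx) - 1 \leq 2|X(x)|$ wherever $X(x) \leq 1/2$. The remaining $x$ form a set of $\mu$-measure at most $(4\delta_o)^q$, on which we use $g_s \leq e^\ell$. Their contribution to the norm is at most $e^\ell(4\delta_o)^{q/6} \leq (4\delta_o)^2 \leq C\sqrt{\kappa}$. This proves \eqref{eq_gclose}.

Let $s,s' \in W_{\delta_o}$. By \eqref{eq_gclose} and Proposition \ref{prop_conc}, each of the three factors in \eqref{eq_factor} is within $C\sqrt{\kappa}$ of $1$ in $L^6(\mu_s \otimes \mu_{s'})$. By H\"older's inequality, $R^\psi$ is within $C\sqrt{\kappa}$ of $1$ in $L^2(\mu_s \otimes \mu_{s'})$. Both $P$ and $Q$ are mixtures of the densities $\phi_s \otimes \phi_{s'}$, so
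\[
\int (R^\psi - 1)^2(P + Q) \leq C\kappa.
\]
Write $P - Q = (\sqrt{P} + \sqrt{Q})(\sqrt{P} - \sqrt{Q})$. The Cauchy--Schwarz inequality and the second inequality in \eqref{eq_standard} give
\begin{equation}
\label{eq_gap}
\int R^\psi P - \int R^\psi Q = \int (R^\psi - 1)(P - Q) \leq C\sqrt{\kappa I}.
\end{equation}
By Lemma \ref{lem_moment} with $j = 1$, we have $\int R^\psi Q \leq 1$. On the other hand, pairing with the unit vector $w_s$ and then using Jensen's inequality, we find
\[
\int R^\psi P = \int \Big\| \int \frac{v_x}{G(x)} \, d\mu_s(x) \Big\|^2 d\tau(s) \geq \int \Big( \int g_s \, d\mu_s \Big)^2 d\tau(s) \geq e^{2J/q},
\]
because $J = q\,\bE\log g_s(x_1)$. So \eqref{eq_gap} yields $2J/q \leq C\sqrt{\kappa I}$, as required.
\end{proof}

\subsection{The measure of $W_\delta$}

Let $0 < \delta \leq 1$, and put
\[
n = \big\lceil C_3 \, \ell\delta^{-2}\log(2\ell/\delta) \big\rceil \qand y = e^{-nq\delta^2/16}.
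\]
We have $\log(en) \leq \log C_3 + C\log(2\ell/\delta)$ whenever $C_3 \geq 1$. Thus, if $C_3$ is a sufficiently large absolute constant, then
\[
(en)^{-C_2q\ell} \geq 2y \qand y^2 \geq (\delta/2\ell)^{C_3q\ell}.
\]

Suppose first that $\delta \geq \delta_o$. Then $1 \leq \sqrt{C_1q\ell} \leq q\delta^2/32$, and so
\[
2^n \leq e^{n\sqrt{C_1q\ell}} \leq y^{-1/2}.
\]
By Lemma \ref{lem_global}, we may apply Lemma \ref{lem_pin} with $\omega = \phi^o$, $\tau = m$, $M = C_1q\ell$ and $b = 1$. The integrand there is always at most $1$. By \eqref{eq_overlap}, it is at most $2^ny^2 \leq y^{3/2}$ when $s^{-1}s' \notin W_\delta$. Hence $m(W_\delta) + y^{3/2} \geq 2y^{3/2}$, and
\begin{equation}
\label{eq_coarse}
m(W_\delta) \geq y^2 \geq (\delta/2\ell)^{C_3q\ell}.
\end{equation}

Now suppose that $\delta < \delta_o$. By Lemma \ref{lem_local}, we may apply Lemma \ref{lem_pin} with $\omega = \phi$, $M = C_2q\ell$, $b = 0$ and $\tau$ uniform on $W_{\delta_o}$. Under $\tau \otimes \tau$, the event $s^{-1}s' \in W_\delta$ has probability at most $m(W_\delta)/m(W_{\delta_o})$. So \eqref{eq_overlap} gives
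\[
\frac{m(W_\delta)}{m(W_{\delta_o})} + y^2 \geq 2y.
\]
Together with \eqref{eq_coarse} at radius $\delta_o$, this shows that $m(W_\delta) \geq (\delta/2\ell)^{2C_3q\ell}$. The proof of Proposition \ref{prop_vol} is complete.

\section{Proof of Proposition \ref{prop_bohr}}
\label{sec:bohr}

We first magnify the scale $\delta$ by taking a tensor power. Let $M = \lceil 5/\delta^2 \rceil$, and put
\[
d(g) = \big\|(\theta(g)w)^{\otimes M} - w^{\otimes M}\big\|, \quad \textrm{so that} \quad 1 - \tfrac{1}{2}d(g)^2 = \big(1 - \tfrac{1}{2}|g|_w^2\big)^M.
\]
Recall that $1 - \frac{1}{2}|g|_w^2 = \langle \theta(g)w,w \rangle \geq 0$. Hence $d(g)^2 \leq M|g|_w^2$, and $d \leq 1/200$ on $W := W_{\delta/500}$. Conversely, if $d(g) \leq 4/3$, then $e^{-M|g|_w^2/2} \geq 1/9$, and so $g \in W_\delta$. It therefore suffices to find $S$ such that $d \leq 4/3$ on $U_{S,1}$.

Decompose $\theta^{\otimes M}$ as an orthogonal sum of irreducible representations. We can then write $w^{\otimes M} = \sum_i \sqrt{p_i}\,\xi_i$, where $(p_i)$ is a countable probability vector and the $\xi_i$ are unit vectors in mutually orthogonal irreducible subrepresentations $\sigma_i$. With $d_i(g) = \|\sigma_i(g)\xi_i - \xi_i\|$, we have
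\[
d^2 = \sum_i p_id_i^2 \qand d_i(g) \leq |g|_{\sigma_i} \leq 2.
\]
Let $n = \lceil 10^4D \rceil$. Draw $i_1,\ldots,i_n,i_1',\ldots,i_n'$ independently according to $(p_i)$, and define
\[
\Delta = \Big( \frac{1}{n}\sum_{k=1}^n d_{i_k}^2 \Big)^{1/2}, \qquad
\Delta' = \Big( \frac{1}{n}\sum_{k=1}^n d_{i_k'}^2 \Big)^{1/2}, \qquad
\Theta = \big(\Delta^2 + \Delta'^2\big)^{1/2}.
\]
These three functions on $K$ are continuous, symmetric and subadditive. We claim that for some choice of $i_1,\ldots,i_n$,
\begin{equation}
\label{eq_claim}
\Delta(g) \leq 1 \quad \Longrightarrow \quad d(g) \leq 4/3, \qquad \textrm{for all $g \in K$}.
\end{equation}
Given this, let $S$ consist of the non-trivial classes among $\sigma_{i_1},\ldots,\sigma_{i_n}$. Then $\Delta \leq 1$ on $U_{S,1}$, and the proposition follows.

Suppose that \eqref{eq_claim} fails for every choice. Given $i_1,\ldots,i_n$, fix $g$ with $\Delta(g) \leq 1$ and $d(g) > 4/3$. Conditionally on these indices, $\Delta'(g)^2$ has mean greater than $16/9$ and variance at most $4/n$. By Chebyshev's inequality, the event
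\[
E_1 = \big\{ \textrm{some $g \in K$ has $\Delta(g) \leq 1$ and $\Delta'(g) \geq 1.3$} \big\}
\]
has probability at least $0.9$. Since $\bE\,\Theta^2 = 2d^2$, Markov's inequality shows that
\[
E_2 = \Big\{ \frac{1}{m(W)}\int_W \Theta^2 \, dm \leq \frac{1}{2000} \Big\}
\]
also has probability at least $0.9$.

Condition on the unordered pairs $\{i_k,i_k'\}$. They determine $\Theta$, and hence whether $E_2$ occurs. Suppose that it does. Then $m\{\Theta \leq 1/20\} \geq e^{-D}/2$. Fix a maximal set $\Sigma \subset K$ such that $\Theta(h^{-1}h') > 1/10$ for all distinct $h,h' \in \Sigma$. The translates $h\{\Theta \leq 1/20\}$, for $h \in \Sigma$, are disjoint, so $|\Sigma| \leq 2e^D$.

If $E_1$ occurs too, then by maximality some $h \in \Sigma$ has $\Delta(h) \leq 1.1$ and $\Delta'(h) \geq 1.2$. In particular,
\[
\frac{1}{n}\sum_{k=1}^n \big( d_{i_k'}(h)^2 - d_{i_k}(h)^2 \big) \geq \frac{1}{5}.
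\]
For fixed $h$, the summands are conditionally independent, symmetric and at most $4$ in absolute value. By Hoeffding's inequality, the last display has conditional probability at most $e^{-n/800}$. Summing over $h \in \Sigma$, we obtain
\[
0.8 \leq \mathbb{P}(E_1 \cap E_2) \leq 2e^{D - n/800},
\]
which is false since $n \geq 10^4D$ and $D \geq 1$. This establishes \eqref{eq_claim}, and with it Proposition \ref{prop_bohr}.

\end{document}
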